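\documentclass[a4paper, 11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{tikz-cd}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fil}{\mathrm{fil}}
\newcommand{\Xt}{\widetilde{X}}
\newcommand{\Qt}{\widetilde{Q}}
\DeclareMathOperator{\gr}{gr}

\newtheorem{xxthm}{Theorem}
\newtheorem{xxcor}[xxthm]{Corollary}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
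\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Euclidean Embeddings of Stably Parallelisable Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove that every closed stably parallelisable $n$-manifold embeds smoothly in Euclidean space of dimension $5n/3+O(\sqrt n)$. More generally, a closed $n$-manifold or compact $n$-polyhedron that immerses in dimension $2n-d$ embeds in dimension $2n-d/3+O(\sqrt d)$, and there is a similar comparison between regular homotopy and isotopy. These results follow from a vanishing theorem for maps from a norm to a free $C_2$-spectrum. We prove it using a filtration of the $C_2$-equivariant sphere spectrum, built from configuration spaces, whose geometric fixed points carry an extra grading.
\end{abstract}

\maketitle

\section{Introduction}

Whitney's theorem says that every closed smooth $n$-manifold embeds in $\R^{2n}$ \cite{Whi44}. For immersions, the work of Hirsch \cite{Hir59} shows that the least possible dimension is determined by the tangent bundle. For example, a closed stably parallelisable $n$-manifold immerses in $\R^{n+1}$. It is natural to ask how much of such a saving can be kept when the immersion is required to be injective.

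Stably parallelisable manifolds are the basic test case. Hsiang and Szczarba \cite{HS63} showed that they need not embed in bounded codimension, and a conjecture commonly attributed to Hirsch predicts that about $3n/2$ dimensions suffice. Bounds of this size are known for homology spheres, by work of Haefliger \cite{Hae63}, and for highly connected manifolds, by work of De Sapio \cite{DeS65}. Without a connectivity assumption, we know of no published bound of the form $(2-\epsilon)n$. A survey of the subject is given by Skopenkov \cite{Sko08}.

In the metastable range, Haefliger \cite{Hae63} and Weber \cite{Web67} reduce the embedding problem for $M$ to the existence of a $C_2$-equivariant map from the deleted product $M\times M\setminus\Delta$ to a sphere. The obstruction is an Euler class in equivariant stable cohomotopy. Its image in mod $2$ cohomology is well understood: if $M$ immerses in $\R^m$, then the cohomological obstruction to embedding $M$ in $\R^{m+1}$ vanishes, see Crabb \cite[Section 4]{Cra25}. The focus of this paper is a statement of the same kind for the full obstruction.

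\subsection*{Main results and organisation}

Our first result concerns Hirsch's problem.

\begin{xxthm}[{Corollary \ref{cor: parallelisable}}]\label{thm A}
Every closed stably parallelisable $n$-manifold embeds smoothly in $\R^m$ for all
\[
m\geq \tfrac{5}{3}n+2\sqrt n+2.
\]
\end{xxthm}

This falls short of the conjectured coefficient $3/2$, and we do not know whether $5/3$ is optimal. Theorem \ref{thm A} is a special case of the following comparison, in which embeddings and isotopies are smooth for manifolds and piecewise linear for polyhedra.

\begin{xxthm}[{Theorem \ref{thm: embedding}}]\label{thm B}
Let $M$ be a closed smooth $n$-manifold or a compact $n$-polyhedron. Let $d$ and $j$ be integers with $1\leq d\leq n$ and $0\leq j\leq d/3-2\sqrt d$.
\begin{enumerate}
\item If $M$ immerses in $\R^{2n-d}$, then $M$ embeds in $\R^{2n-j}$.
\item Regularly homotopic embeddings of $M$ in $\R^{2n+1-d}$ become isotopic in $\R^{2n+1-j}$.
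\end{enumerate}
If $M$ is a closed $z$-connected manifold, then the same holds for
\[
0\leq j\leq \min\{(d+2z)/3,\ d/2\}-2\sqrt d.
\]
\end{xxthm}

Let $\alpha(n)$ be the number of ones in the binary expansion of $n$. The embedding conjecture predicts that every closed $n$-manifold embeds in $\R^{2n-\alpha(n)+1}$, see \cite[Section 2]{Sko08}. Combining Theorem \ref{thm B} with Cohen's immersion theorem \cite{Coh85} gives asymptotically one third of the predicted saving, with no restriction on $n$.

\begin{xxcor}[{Corollary \ref{cor: alpha}}]
Every closed smooth $n$-manifold embeds smoothly in $\R^m$ for all $m\geq 2n-\alpha(n)/3+2\sqrt{\alpha(n)}+1$.
\end{xxcor}

The key result is a statement in equivariant stable homotopy theory. Here $N$ denotes the norm from spectra to $C_2$-spectra, and $a$ is the Euler class of the sign representation $\sigma$.

\begin{xxthm}[{Theorem \ref{thm: vanishing}}]\label{thm D}
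Let $X$ be a finite connective spectrum, let $Z$ be a finite free $C_2$-spectrum that is $z$-connective with $z\geq 0$, and let $\gamma\colon NX\to Z$ be a map. Let $V=p+q\sigma$ have dimension $d\geq 1$, with $p\geq d/2$. Then
\[
a^{d-j}\gamma(t)=0
\]
for all $t\in\pi_V(EC_{2+}\otimes NX)$ and all integers $0\leq j\leq \min\{(d+2z)/3,\ d/2\}-2\sqrt d$.
\end{xxthm}

In the application, $X$ and $Z$ are shifts of the duals of $M$ and of its deleted product, and $t$ records the double points of an immersion. Theorem \ref{thm D} is close in spirit to the Segal conjecture for norms \cite{Lin80, LNR12}, but we do not use that result.

The proof begins with a filtration of the sphere spectrum due to Hill and Lawson \cite[Theorem 8.3]{HL21}, whose graded pieces are the mod $2$ chains on configuration spaces of $\R^3$. In Section \ref{sec: filtration} we make it equivariant, by letting $C_2$ reflect $\R^3$ in a plane. The number of points on the mirror then gives a grading of its geometric fixed points. In Section \ref{sec: modules} we extend the filtration to $NX$, after improving its connectivity with a Koszul module. This use of cell structures over configuration algebras follows the approach to homological stability of Galatius, Kupers and Randal-Williams \cite{GKRW}.

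Section \ref{sec: vanishing} contains the proof of Theorem \ref{thm D}. In a suitable quotient of the filtration, $t$ is the boundary of a class on geometric fixed points, and we treat each homogeneous component of that class separately. Components of small mirror degree come from a highly connected spectrum. The others live on a low skeleton of $X$, where they can be mapped to a free spectrum. The geometric results are deduced in Section \ref{sec: embeddings}.

\subsection*{Notation and conventions}

We work with genuine $C_2$-spectra and write $\otimes$ for the smash product, $\Sph$ for the sphere spectrum and $H$ for $H\F$. Non-equivariant spectra are regarded as $C_2$-spectra by inflation. We write $\Phi$ for geometric fixed points, and call $Y$ \emph{free} if $\Phi Y\simeq 0$. For a real number $c$, we call $Y$ \emph{$c$-connective} if its underlying homotopy groups vanish in degrees less than $c$. Homology is taken with $\F$-coefficients. In Sections \ref{sec: filtration}--\ref{sec: vanishing} all spectra are localised at $2$, except in Theorem \ref{thm: vanishing}.

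We write $\rho=1+\sigma$, and $|V|=p+q$ for a virtual representation $V=p+q\sigma$. Multiplication by $a$ takes $\pi_V$ to $\pi_{V-\sigma}$. We set $Y_h=EC_{2+}\otimes Y$. Isotropy separation gives natural exact sequences
\begin{equation}\label{eq: isotropy}
\pi_{p+1}\Phi Y\xrightarrow{\ \partial_V\ }\pi_V Y_h\longrightarrow \pi_V Y,\qquad a\,\partial_V=\partial_{V-\sigma}.
\end{equation}
Since $\pi_VY_h=\pi_0\big((S^{-V}\otimes Y)_{hC_2}\big)$, we also have
\begin{equation}\label{eq: orbits}
\pi_VY_h=0\quad\text{if $Y$ is $c$-connective for some $c>|V|$.}
\end{equation}

\section{An equivariant filtration of the sphere spectrum}\label{sec: filtration}

In the non-equivariant setting, Hill and Lawson filter the sphere spectrum by placing the element $2$ in filtration one, in a way that respects $E_3$-operations. The construction is a relative tensor product over a free $E_3$-algebra. In this section we carry it out equivariantly, with the class $[C_2]$ of the Burnside ring in place of $2$. The reason for this choice is that $[C_2]$ vanishes on geometric fixed points.

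\subsection{Filtered spectra and norms}

A \emph{filtered spectrum} $Y$ is a sequence $\cdots\to F^2Y\to F^1Y\to F^0Y$, and we put $F^wY=F^0Y$ for $w<0$. Filtered spectra are symmetric monoidal under Day convolution. The functors $F^0$ and $\gr$, where $\gr^wY=F^wY/F^{w+1}Y$, are symmetric monoidal and preserve colimits. An ordinary spectrum is regarded as filtered with $F^1=0$. For $w\geq 0$, define the shift $Y(w)$ and the double $Y^{[2]}$ by
\[
F^i\big(Y(w)\big)=F^{i-w}Y,\qquad F^iY^{[2]}=F^{\lceil i/2\rceil}Y.
\]

For a graded spectrum $L=(L_w)_{w\geq 0}$, we call $w$ the \emph{weight}, and use the same notation for shifting and doubling weights. Put $|L|=\bigoplus_w L_w$, and define $L^{\fil}$ by $F^wL^{\fil}=\bigoplus_{i\geq w}L_i$. There is a symmetric monoidal natural map $|L|\to L^{\fil}$, which on associated graded objects is the projection to $L_0$. All of this applies equally to $C_2$-spectra.

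The norm of a filtered or graded spectrum $Y$ is $Y\otimes Y$ with the swap action, formed in orthogonal spectra from a cofibrant model. We use the following standard properties, see \cite[Appendix B]{HHR16} and, for the filtered setting, \cite[Section 3]{Car25}.
\begin{itemize}
\item $N$ is symmetric monoidal, preserves sifted colimits and commutes with $F^0$, $|-|$ and $(-)^{\fil}$. Moreover $N(Y(w))\simeq (NY)(2w)$.
\item There is a symmetric monoidal natural equivalence $\Phi NY\simeq Y^{[2]}$.
\item A cofibre sequence $Y'\to Y\to Y''$ gives a finite filtration of $NY$ with quotients $NY'$, $C_{2+}\otimes Y'\otimes Y''$ and $NY''$. The same holds for modules.
\end{itemize}

\subsection{Configuration algebras}

Let $C_2$ act on the cube $(0,1)^2\times(-1,1)$ by reflecting the last coordinate, and let $\cD$ be its little cubes operad. The space $\cC$ of finite subsets of the cube is a $\cD$-algebra, graded by cardinality. It is equivalent to the free $\cD$-algebra on a fixed point, see \cite{GM17}.

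\begin{definition}
Let $A=\Sigma^\infty_+\cC$, a graded $C_2$-spectrum, and let $B$ be its underlying graded spectrum. Let $P$ be the suspension spectrum of the space of finite subsets of $(0,1)^2$. We regard all three as graded $E_2$-algebras using the first two coordinates. For each of them, $\eta$ denotes the projection to the weight zero part $\Sph$.
\end{definition}

Thus $B$ is the free $E_3$-algebra and $P$ is the free $E_2$-algebra on a class $v$ of degree zero and weight one. There are maps of graded $E_2$-algebras in $C_2$-spectra
\[
\iota\colon P\to A,\qquad \nu\colon NB\to A.
\]
The map $\iota$ places a configuration on the mirror. The map $\nu$ is given by $(x,y)\mapsto\mu(x,\bar y)$, where $\mu\in\cD(2)$ consists of the upper and lower halves of the cube and $\bar y$ is the image of $y$ under the involution. It is an $E_2$-map because $\mu$ interchanges with the operations in the first two coordinates.

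A symmetric configuration is the same as a configuration on the mirror together with a configuration in the open upper half. This gives an equivalence of graded $E_2$-algebras
\begin{equation}\label{eq: fixed A}
\Phi A\simeq P\otimes B^{[2]},
\end{equation}
under which $\Phi\iota$ and $\Phi\nu$ are the inclusions of the two factors.

\begin{lem}\label{lem: augmentation}
There is a map of $\cD$-algebras $\varepsilon\colon|A|\to\Sph$ sending the generator to $[C_2]$. Its underlying map $\varepsilon_B\colon |B|\to\Sph$ is the $E_3$-map with $v\mapsto 2$. There are compatible equivalences of $E_2$-maps
\[
\varepsilon\circ\nu\simeq N\varepsilon_B,\qquad \Phi\varepsilon\simeq\eta\otimes\varepsilon_B .
\]
\end{lem}

\begin{proof}
Let $\cD_\infty$ be the union over $i$ of the little cubes operads of
\[
(0,1)^2\times(-1,1)\times\big((0,1)\times(-1,1)\big)^i.
\]
This is a genuine $E_\infty$-operad, and its free algebra $\cC_\infty$ on a fixed point is equivalent to the space of finite subsets of a complete universe. As $\Sph$ is a commutative ring spectrum, it is a $\cD_\infty$-algebra. Hence there is a map of $\cD_\infty$-algebras $\varepsilon_\infty\colon\Sigma^\infty_+\cC_\infty\to\Sph$ sending the generator to $[C_2]$. We let $\varepsilon$ be its restriction along $\cC\to\cC_\infty$.

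The formula for $\nu$ makes sense in any $\cD$-algebra and is natural. For $\Sph$ it gives the canonical equivalence $N\Sph\simeq\Sph$. This proves the first equivalence, and applying $\Phi$ identifies the restriction of $\Phi\varepsilon$ to the second factor of \eqref{eq: fixed A} with $\varepsilon_B$.

The fixed points of $\cC_\infty$ form the $E_\infty$-space of finite $C_2$-sets, which is the product of the $E_\infty$-spaces of trivial and of free $C_2$-sets. Therefore $\Phi\Sigma^\infty_+\cC_\infty$ is the coproduct of the free $E_\infty$-ring on $v$ and a second $E_\infty$-ring. The factors of \eqref{eq: fixed A} map to the corresponding factors here. The $E_\infty$-map $\Phi\varepsilon_\infty$ sends $v$ to $\Phi[C_2]=0$. It is therefore homotopic, relative to the second factor, to the map that is the weight zero projection on the first factor. Restricting this homotopy to $\Phi|A|$ proves the second equivalence.
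\end{proof}

We need three classical facts about these algebras. Firstly, by F.~Cohen's calculation \cite[Part III]{CLM76},
\begin{equation}\label{eq: homology}
H_*B=\F[x_{i,l}: i,l\geq 0],\qquad H_*P=\F[h_i:i\geq 0],
\end{equation}
where $x_{i,l}$ has weight $2^{i+l}$ and degree $2^{i+l+1}-2^i-1$, and $h_i$ maps to $x_{i,0}$. In particular, for $w\geq 1$ the homology of $B_w$ lies in degrees at most $2w-2$.

Secondly, the bar construction on $P$ with respect to $\eta$ is the free $E_1$-algebra on a class of degree one and weight one \cite{GKRW}. That is,
\begin{equation}\label{eq: bar P}
(\Sph\otimes_P\Sph)_i\simeq S^i\qquad(i\geq 0).
\end{equation}

Thirdly, the tensor product formed using $\varepsilon_B$ and $\eta$ is
\begin{equation}\label{eq: Mahowald}
\Sph\otimes_{|B|}\Sph\simeq H.
\end{equation}
Indeed, after the change of generator $v\mapsto 1-v$ the two maps send $v$ to $-1$ and $1$. The left side is then the Thom spectrum of the non-trivial double loop map on $\Omega^2S^3$, which is $H$ by Mahowald's theorem \cite{Mah77}.

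\subsection{The filtration}

We form relative tensor products of $E_2$-algebras as bar constructions in the first coordinate. The result is an $E_1$-algebra in the second coordinate, and all modules below are modules for this second product.

\begin{definition}
Define the filtered $E_1$-algebra $\cS$ in $C_2$-spectra by
\[
\cS=\Sph\otimes_{|A|}A^{\fil},
\]
the realisation of the simplicial algebra $[i]\mapsto|A|^{\otimes i}\otimes A^{\fil}$ whose first face is induced by $\varepsilon$. Let $\cB=\Sph\otimes_{|B|}B^{\fil}$ be its underlying filtered algebra. Let $\cI=\Sph\otimes_{|P|}P^{\fil}$, formed using $\eta$, and let $\cH=\Sph\otimes_{|A|}\Sph$, formed using $\varepsilon$ and $\eta$.
\end{definition}

The algebra $\cB$ is the filtration of \cite[Theorem 8.3]{HL21}. By construction and \eqref{eq: Mahowald},
\[
F^0\cS\simeq\Sph,\qquad \gr\cS\simeq\cH\otimes A,\qquad \gr\cB\simeq H\otimes B.
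\]
By Lemma \ref{lem: augmentation}, the maps $\iota$ and $\nu$ induce maps of $E_1$-algebras $P^{\fil}\to\cS$ and $N\cB\to\cS$. By the same lemma and \eqref{eq: fixed A}, the geometric fixed points of the simplicial algebra defining $\cS$ split as a tensor product. Hence
\begin{equation}\label{eq: fixed S}
\Phi\cS\simeq\cI\otimes\cB^{[2]},
\end{equation}
where $P^{\fil}$ maps to the first factor and $\Phi N\cB\simeq\cB^{[2]}$ is the second factor.

The ring $\cH$ is a variant of the Thom spectrum studied by Behrens and Wilson \cite{BW18}. We only need the following vanishing property, which we prove directly.

\begin{lem}\label{lem: H vanishing}
Let $V=p+q\sigma$, and let $Y$ be a finite $C_2$-spectrum. Suppose that the underlying homology of $Y$ lies in degrees less than $|V|$, and that the homology of $\Phi Y$ lies in degrees at most $p+1$. Then $\pi_V(\cH\otimes Y)=0$.
\end{lem}

\begin{proof}
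The underlying spectrum of $\cH$ is $H$. By \eqref{eq: fixed A}, Lemma \ref{lem: augmentation}, \eqref{eq: bar P} and \eqref{eq: Mahowald}, we have $\Phi\cH\simeq\bigoplus_{i\geq 0}\Sigma^iH$. Let $\cH^b$ be the Borel completion of $\cH$. Then $\Phi\cH^b=H^{tC_2}$ has homotopy group $\F$ in every degree.

The class $[C_2]$ is zero in $\pi_0\cH$, since it is identified with $\eta(v)=0$. The cofibre sequence $\Sph\to C_{2+}\to S^{1-\sigma}$ therefore gives a class $u\in\pi_{1-\sigma}\cH$ whose underlying class is $1$. This class is invertible in $\cH^b$, so the powers of $\Phi u\in\pi_1\Phi\cH$ have non-zero image in $\pi_*H^{tC_2}$. Hence $\Phi\cH\to\Phi\cH^b$ is an isomorphism on homotopy groups in non-negative degrees.

Let $E$ be the fibre of $\cH\to\cH^b$. Its underlying spectrum is zero, and the homotopy groups of $\Phi E$ are $\F$ in degrees at most $-2$ and zero otherwise. Thus
\[
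\pi_V(E\otimes Y)=\pi_p(\Phi E\otimes\Phi Y)=0.
\]
Also $\pi_V(\cH^b\otimes Y)=\pi_0\big((S^{-V}\otimes \cH\otimes Y)^{hC_2}\big)$ is zero, because the underlying homotopy of $S^{-V}\otimes\cH\otimes Y$ lies in negative degrees.
\end{proof}

\section{Filtered modules}\label{sec: modules}

The homology of $B_w$ begins in degree zero, because of the powers of $h_0$. We would like filtration $w$ to be nearly $w$-connective. In this section we achieve this by killing finitely many of the classes $h_i$, at the cost of a controlled power of $a$. We then lift finite spectra to modules over $\cB$.

Throughout this section we fix an integer $r\geq 1$, and put
\[
k=2^r-1,\qquad\delta=2^{-r}.
\]

\subsection{The Koszul module}

The classes $h_i$ need not be spherical, so we kill them by truncating a cell structure on the $P$-module $\Sph$.

\begin{lem}\label{lem: Koszul}
There is a graded right $P$-module $K$, built from cells $\Sigma^iP(i)$ for $0\leq i\leq k$, with the following properties. Here $L=K\otimes_PA$.
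\begin{enumerate}
\item $K_e$ is a finite spectrum with cells in dimensions between $(1-\delta)e$ and $e$.
\item $L_w$ is a finite $C_2$-spectrum which is $(1-\delta)w$-connective, and whose underlying homology lies in degrees at most $2w$.
\item The homology of $\Phi L_w$ lies in degrees at most $w$.
\end{enumerate}
\end{lem}

\begin{proof}
We construct modules $K^{(i)}\to\Sph$, starting with $K^{(0)}=P$. We require that the cofibre is concentrated in weights greater than $i$, and that $K^{(i)}\otimes_P\Sph$ is the part of $\Sph\otimes_P\Sph$ of weight at most $i$. Let $E$ be the cofibre of $K^{(i-1)}\to\Sph$. In its lowest weight, $E_i\simeq(E\otimes_P\Sph)_i\simeq S^i$ by \eqref{eq: bar P}. We define $K^{(i)}$ as the pullback of $\Sph\to E$ along the resulting map $\Sigma^iP(i)\to E$. Finally, put $K=K^{(k)}$.

As $H\otimes P$ is an $E_2$-algebra, we can form the iterated cofibre
\[
K'=(H\otimes P)/(h_0,\dots,h_{r-1}),
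\]
which has homotopy $\F[h_i:i\geq r]$. Both $K'$ and $H\otimes K$ are built from free $(H\otimes P)$-modules on generators of weight at most $k$. Both map to $H$ with cofibre concentrated in weights greater than $k$. There are no non-trivial maps from a module of the first kind to a module of the second kind, so the two maps to $H$ lift through each other and $H\otimes K\simeq K'$. Since $H_*B$ is free over $H_*P$, we obtain
\[
H_*K=\F[h_i:i\geq r],\qquad H_*L=\F[x_{i,l}: l\geq 1\text{ or }i\geq r].
\]

For $i\geq r$, the degree $2^i-1$ of $h_i$ lies between $(1-\delta)2^i$ and $2^i$. For $l\geq 1$, the degree of $x_{i,l}$ lies between its weight and twice its weight. The spectra $K_e$ and $L_w$ are finite and $2$-local, so (1) and (2) follow. For (3), use that $\Phi L\simeq K\otimes B^{[2]}$ by \eqref{eq: fixed A}.
\end{proof}

\begin{definition}
Define the filtered right $N\cB$-module
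\[
T=K^{\fil}\otimes_{P^{\fil}}\cS,
\]
and put $R=F^0T$. The bottom cell of $K$ gives a map $\Sph\to R$.
\end{definition}

The next proposition contains the extra grading on geometric fixed points. We call the index $m$ the \emph{mirror degree}.

\begin{prop}\label{prop: T}
The module $T$ has the following properties.
\begin{enumerate}
\item $\gr^wT\simeq\cH\otimes L_w$.
\item $F^wT$ is connective and $(1-\delta)w$-connective, for all $w$.
\item There is an equivalence of right $\cB^{[2]}$-modules
\[
\Phi T\simeq\bigoplus_{m\geq 0}J_m\otimes\cB^{[2]},
\]
where $J_m$ is a filtered spectrum with $F^{m+1}J_m\simeq 0$. For $0\leq e\leq m$, the spectrum $\gr^eJ_m$ is finite, with cells in dimensions between $m-\delta e$ and $m$.
\end{enumerate}
\end{prop}

\begin{proof}
The simplicial algebra defining $\cS$ lies under $A^{\fil}$. Hence $T$ is the realisation of $[i]\mapsto|A|^{\otimes i}\otimes L^{\fil}$. On associated graded objects the last face acts through $\eta$, which gives (1). Part (2) follows since $|A|$ is connective and $F^wL^{\fil}$ is $(1-\delta)w$-connective.

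By \eqref{eq: fixed S}, we have $\Phi T\simeq J\otimes\cB^{[2]}$, where $J=K^{\fil}\otimes_{P^{\fil}}\cI$ is the realisation of $[i]\mapsto|P|^{\otimes i}\otimes K^{\fil}$. The first face is now induced by $\eta$, which preserves weight. So all the simplicial operators preserve the sum of the weights of the tensor factors. Let $J_m$ be the summand on which this sum is $m$. Then $F^{m+1}J_m\simeq 0$, and \eqref{eq: bar P} gives
\[
\gr^eJ_m\simeq(\Sph\otimes_P\Sph)_{m-e}\otimes K_e\simeq\Sigma^{m-e}K_e.
\]
Part (3) now follows from Lemma \ref{lem: Koszul}.
\end{proof}

Passing from $\Sph$ to $R$ loses little information.

\begin{lem}\label{lem: R}
Let $Y$ be a $C_2$-spectrum. If $y\in\pi_VY$ maps to zero in $\pi_V(R\otimes Y)$, then $a^ky=0$.
\end{lem}

\begin{proof}
Let $g\colon\bar R\to\Sph$ be the fibre of $\Sph\to R$. As $y$ lifts to $\bar R\otimes Y$, it suffices to show that $a^kg\colon\bar R\to S^{k\sigma}$ is null.

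We have $R\simeq|K|\otimes_{|P|}\Sph$, formed using $\varepsilon\iota$. So $\bar R$ is built from the spheres $S^0,\dots,S^{k-1}$ with trivial action. Since $\Phi(\varepsilon\iota)\simeq\eta$, the spectrum $\Phi R$ is graded and $\Sph\to\Phi R$ is the inclusion of its weight zero summand. Hence $\Phi g$ is null, and so the composite $\bar R\to\Sph\to S^{\infty\sigma}$ is null. The fibre of $S^{k\sigma}\to S^{\infty\sigma}$ is free and $k$-connective, so every map from $\bar R$ to it is null. Therefore $a^kg$ is null.
\end{proof}

\subsection{Filtered lifts of finite spectra}

Let $X$ be a finite connective spectrum. Choose a minimal cell structure, that is, one whose cellular differential is zero mod $2$. We write $X_b$ for the $b$-skeleton. The following lemma places a cell of dimension $i$ in filtration $\lfloor i/2\rfloor$.

\begin{lem}\label{lem: lift}
There are filtered left $\cB$-modules $0=\Xt_{-1}\to\Xt_0\to\Xt_1\to\cdots$ which give the skeleta of $X$ on applying $F^0$, such that $\Xt_i$ is obtained from $\Xt_{i-1}$ by attaching one cell $\Sigma^i\cB(\lfloor i/2\rfloor)$ for each $i$-cell of $X$.

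Moreover, for each $b\geq 0$ there is a map of $\cB$-modules $\Xt_b\to\cB(\lfloor b/2\rfloor)\otimes X_b$ which is the identity on $F^0$.
\end{lem}

\begin{proof}
Suppose that $\Xt_{i-1}$ has been constructed, and put $w=\lfloor i/2\rfloor$. We must lift each attaching map $S^{i-1}\to X_{i-1}$ to $F^w\Xt_{i-1}$. The obstruction lies in $\pi_{i-1}$ of $F^0\Xt_{i-1}/F^w\Xt_{i-1}$.

A cell of dimension $i'$, with $w'=\lfloor i'/2\rfloor$, contributes $\Sigma^{i'}(F^0\cB/F^{w-w'}\cB)$ to this quotient. The contribution is zero if $w'\geq w$, and is $\Sigma^{i'}H$ with $i'\leq 2w-1$ if $w'=w-1$. If $w'\leq w-2$, then by \eqref{eq: homology} its homotopy lies in degrees at most $i'+2(w-w'-1)-2\leq 2w-3$. So the obstruction group vanishes if $i=2w+1$. If $i=2w$, it injects into the group of mod $2$ cellular $(i-1)$-chains, and the obstruction maps to the boundary of the cell. This is zero by minimality.

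For the last statement, put $Y=\cB(\lfloor b/2\rfloor)\otimes X_b$. Then $F^wY\simeq F^0Y$ for all $w\leq\lfloor b/2\rfloor$. By induction over the cells of $\Xt_b$, the functor $F^0$ induces an equivalence from the spectrum of module maps $\Xt_b\to Y$ to the spectrum of maps $X_b\to X_b$.
\end{proof}

We write $\Xt$ for $\Xt_b$ with $b$ large.

\section{The vanishing theorem}\label{sec: vanishing}

In mod $2$ cohomology, the Borel cohomology of a norm is known explicitly, and its $a$-power torsion is killed by $a$. For stable homotopy we replace this calculation by a truncation of the norm whose geometric fixed points we can describe. We keep the notation $r$, $k$, $\delta$, $X$ and $\Xt$ of Section \ref{sec: modules}, and fix an integer $W\geq 1$.

\subsection{The truncated norm}

\begin{definition}
For a filtered left $\cB$-module $Y$, define
\[
\Qt(Y)=T\otimes_{N\cB}NY,\qquad Q(Y)=F^0\Qt(Y)/F^W\Qt(Y).
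\]
Since $F^0\Qt(Y)\simeq R\otimes N(F^0Y)$, there is a natural map $R\otimes N(F^0Y)\to Q(Y)$.
\end{definition}

\begin{prop}\label{prop: Q}
Let $Y$ be $\Xt$ or one of its skeleta.
\begin{enumerate}
\item The fibre of $R\otimes N(F^0Y)\to Q(Y)$ is $(1-\delta)W$-connective.
\item If $V=p+q\sigma$ satisfies $|V|>2W$ and $p+1\geq W$, then $\pi_VQ(Y)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
The cell structure on $Y$ gives a finite filtration of $\Qt(Y)$ with quotients $T(f)\otimes D$, where either
\[
D=S^{i\rho},\quad f=2\lfloor i/2\rfloor,\qquad\text{or}\qquad D=C_{2+}\otimes S^{i+i'},\quad f=\lfloor i/2\rfloor+\lfloor i'/2\rfloor .
\]
In both cases the underlying dimension of $D$ lies between $2f$ and $2f+2$, and $\Phi D$ is either zero or a sphere of dimension at most $f+1$.

By Proposition \ref{prop: T}(2), the spectrum $F^{W-f}T\otimes D$ is $((1-\delta)(W-f)+2f)$-connective. This proves (1).

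By Proposition \ref{prop: T}(1), $Q(Y)$ has a finite filtration with quotients $\cH\otimes L_w\otimes D$, where $w+f\leq W-1$. By Lemma \ref{lem: Koszul}, the underlying homology of $L_w\otimes D$ lies in degrees at most $2w+2f+2\leq 2W$. The homology of its geometric fixed points lies in degrees at most $w+f+1\leq W$. Part (2) now follows from Lemma \ref{lem: H vanishing}.
\end{proof}

The functor $Q$ is not exact, but its geometric fixed points are. By Proposition \ref{prop: T}(3), we have $\Phi\Qt(Y)\simeq\bigoplus_mJ_m\otimes Y^{[2]}$. This gives a natural splitting
\begin{equation}\label{eq: splitting}
\Phi Q(Y)\simeq\bigoplus_{m\geq 0}\Psi_m(Y),\qquad \Psi_m(Y)=F^0(J_m\otimes Y^{[2]})/F^W(J_m\otimes Y^{[2]}),
\end{equation}
in which each $\Psi_m$ is an exact functor. The filtration of $J_m$ gives a finite filtration of $\Psi_m(Y)$ with quotients
\begin{equation}\label{eq: pieces}
\gr^eJ_m\otimes\big(F^0Y/F^{\lceil (W-e)/2\rceil}Y\big),\qquad 0\leq e\leq m,\quad e<W.
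\end{equation}

For an integer $c$, let $\tau_{>c}\Xt\to\Xt\to\tau_{\leq c}\Xt$ be the cofibre sequence obtained by taking Postnikov truncations in each filtration. It is a sequence of $\cB$-modules, since each $F^w\cB$ is connective. The next lemma says that every homogeneous class comes either from a connective cover of $\Xt$ or from a skeleton.

\begin{lem}\label{lem: dichotomy}
Let $p$ and $c\geq 0$ be integers, and put $b=c+\lfloor\delta W\rfloor+1$.
\begin{enumerate}
\item If $m<p-c$, then $\pi_{p+1}\Psi_m(\tau_{>c}\Xt)\to\pi_{p+1}\Psi_m(\Xt)$ is surjective.
\item If $m\geq p-c$, then $\pi_{p+1}\Psi_m(\Xt_b)\to\pi_{p+1}\Psi_m(\Xt)$ is surjective.
\end{enumerate}
\end{lem}

\begin{proof}
By exactness, it suffices to show that $\pi_{p+1}\Psi_m(Y)=0$ for the cofibre $Y$. We use \eqref{eq: pieces} and the range of cells in Proposition \ref{prop: T}(3).

For $Y=\tau_{\leq c}\Xt$, each $F^0Y/F^wY$ has homotopy in degrees at most $c+1$. So $\Psi_m(Y)$ has homotopy in degrees at most $m+c+1$, which is less than $p+1$.

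For $Y=\Xt/\Xt_b$, each $F^0Y/F^wY$ is $(b+1)$-connective. So $\Psi_m(Y)$ is $(m-\delta W+b+1)$-connective, and
\[
m-\delta W+b+1\geq p+\lfloor\delta W\rfloor-\delta W+2>p+1.\qedhere
\]
\end{proof}

\subsection{Maps from a norm to a free spectrum}

We first prove the vanishing theorem with all of its parameters visible.

\begin{prop}\label{prop: main}
Let $Z$ be a free $z$-connective $C_2$-spectrum and let $\gamma\colon NX\to Z$ be a map. Let $V=p+q\sigma$ have dimension $d$, and let $\ell\geq 0$ be an integer. Suppose that
\begin{equation}\label{eq: conditions}
2W<d,\qquad W\leq p+1,\qquad (1-\delta)W>\ell,\qquad (1-2\delta)W+z\geq\tfrac32\ell+1.
\end{equation}
Then $a^{d-\ell+k}\gamma(t)=0$ for all $t\in\pi_V(NX)_h$.
\end{prop}

\begin{proof}
Put $U=V-(d-\ell)\sigma$, so that $|U|=\ell$. By Proposition \ref{prop: Q}(1) and \eqref{eq: orbits}, the map
\begin{equation}\label{eq: iso}
\pi_U\big(R\otimes N(F^0Y)\big)_h\longrightarrow\pi_UQ(Y)_h
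\end{equation}
is an isomorphism when $Y$ is $\Xt$ or one of its skeleta. Hence $\gamma$ induces a homomorphism
\[
\Gamma\colon\pi_UQ(\Xt)_h\cong\pi_U(R\otimes NX)_h\longrightarrow\pi_U(R\otimes Z)_h=\pi_U(R\otimes Z).
\]

By Proposition \ref{prop: Q}(2) and \eqref{eq: isotropy}, the image of $t$ in $\pi_VQ(\Xt)_h$ is $\partial_V(s)$ for some $s\in\pi_{p+1}\Phi Q(\Xt)$. So the image of $a^{d-\ell}\gamma(t)$ in $\pi_U(R\otimes Z)$ is $\Gamma\partial_U(s)$. By Lemma \ref{lem: R}, it suffices to show that $\Gamma\partial_U=0$. By \eqref{eq: splitting}, we may check this on a homogeneous class $s\in\pi_{p+1}\Psi_m(\Xt)$. Put $c=\lfloor\ell/2\rfloor$ and $b=c+\lfloor\delta W\rfloor+1$.

First let $m<p-c$. By Lemma \ref{lem: dichotomy}, the class $s$ comes from $\Phi Q(\tau_{>c}\Xt)$. In every filtration, $N(\tau_{>c}\Xt)$ is $(2c+2)$-connective, while $T$ and $N\cB$ are connective. Hence $Q(\tau_{>c}\Xt)$ is $(2c+2)$-connective. As $2c+2>\ell$, we have $\pi_UQ(\tau_{>c}\Xt)_h=0$ by \eqref{eq: orbits}. So $\partial_U(s)=0$ by naturality.

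Now let $m\geq p-c$. By Lemma \ref{lem: dichotomy}, the class $s$ comes from a class $s'\in\pi_{p+1}\Phi Q(\Xt_b)$. Put $\beta=\lfloor b/2\rfloor$, $w=W-2\beta$ and $T_w=R/F^wT$. The map of Lemma \ref{lem: lift} induces a filtered map $\Qt(\Xt_b)\to T(2\beta)\otimes NX_b$ which is the identity on $F^0$. This gives a commutative diagram
\[
\begin{tikzcd}
R\otimes NX_b \arrow[rr, "\gamma"] \arrow[d] & & R\otimes Z \arrow[d] \\
Q(\Xt_b) \arrow[r] & T_w\otimes NX_b \arrow[r, "\gamma"] & T_w\otimes Z.
\end{tikzcd}
\]
The lower row sends $\partial_U(s')$ to zero, because $\partial_U$ is natural and $\Phi(T_w\otimes Z)\simeq 0$. By \eqref{eq: iso} for $Y=\Xt_b$, it follows that $\Gamma\partial_U(s)$ is in the kernel of $\pi_U(R\otimes Z)\to\pi_U(T_w\otimes Z)$.

What remains to show is that this map is injective. Its fibre $F^wT\otimes Z$ is free and $((1-\delta)w+z)$-connective. Since $w\geq W-b\geq(1-\delta)W-\ell/2-1$, the last inequality in \eqref{eq: conditions} gives
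\[
(1-\delta)w+z>(1-2\delta)W-\tfrac12\ell-1+z\geq\ell .
\]
Injectivity follows from \eqref{eq: orbits}.
\end{proof}

We now choose the parameters. In the following statement the spectra are not localised.

\begin{thm}\label{thm: vanishing}
Let $X$ be a finite connective spectrum, let $Z$ be a finite free $C_2$-spectrum that is $z$-connective with $z\geq 0$, and let $\gamma\colon NX\to Z$ be a map. Let $V=p+q\sigma$ have dimension $d\geq 1$, with $p\geq d/2$. Put
\[
\lambda=\min\{(d+2z)/3,\ d/2\}.
\]
Then $a^{d-j}\gamma(t)=0$ for all $t\in\pi_V(NX)_h$ and all integers $0\leq j\leq\lambda-2\sqrt d$.
\end{thm}

\begin{proof}
After inverting $2$, the free spectrum $Z$ is a retract of $C_{2+}\otimes Z$, on which $a$ acts as zero. As $j<d$, it therefore suffices to prove the statement after localising at $2$.

The existence of $j$ forces $d\geq 16$. Choose $r$ with $\sqrt{d/3}\leq 2^r<2\sqrt{d/3}$, and put $W=\lfloor(d-1)/2\rfloor$ and $\ell=j+k$. The convex function $x+2d/(3x)$ takes the value $\sqrt{3d}$ at both ends of the interval containing $2^r$. Hence
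\[
2^r+\tfrac23\delta d\leq\sqrt{3d}\leq 2\sqrt d-\tfrac13,
\]
and so $\ell\leq\lambda-\tfrac43-\tfrac23\delta d$. Using $d/2-1\leq W\leq d/2$, we obtain
\begin{align*}
(1-\delta)W&\geq \tfrac12d-1-\tfrac12\delta d>\ell,\\
(1-2\delta)W+z&\geq\tfrac12d-1-\delta d+z\geq\tfrac32\ell+1.
\end{align*}
Also $2W<d$ and $W\leq p$. So Proposition \ref{prop: main} applies, and $d-\ell+k=d-j$.
\end{proof}

\begin{rem}
The coefficient $1/3$ can be read off from the proof. Up to lower order terms and for $z=0$, the filtration $W$ must pay $\ell/2$ for the skeleton $X_b$ and $\ell$ for the connectivity of $F^wT$. The dimension $d$ must then exceed $2W\approx 3\ell$. We make no claim that this coefficient is optimal.
\end{rem}

\section{The embedding theorems}\label{sec: embeddings}

In this section we apply Theorem \ref{thm: vanishing} to the deleted product. We begin by recalling the two classical results that turn the vanishing of an Euler class into an embedding.

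\subsection{The deleted product}

Let $M$ be a closed smooth $n$-manifold or a compact $n$-polyhedron. Embeddings and isotopies are smooth in the first case and piecewise linear in the second. We let $C_2$ act on $M\times M$ by exchanging the factors. An embedding $f\colon M\to\R^m$ gives an equivariant map
\[
M\times M\setminus\Delta\longrightarrow S(m\sigma),\qquad (x,y)\longmapsto\frac{f(x)-f(y)}{\|f(x)-f(y)\|}.
\]

\begin{thm}[{Haefliger \cite{Hae63}, Weber \cite{Web67}}]\label{thm: HW}
The induced map from isotopy classes of embeddings $M\to\R^m$ to equivariant homotopy classes of maps $M\times M\setminus\Delta\to S(m\sigma)$ is surjective if $2m\geq 3n+3$, and bijective if $2m\geq 3n+4$.
\end{thm}

Let $Y$ be a finite free $C_2$-complex and let $Y'$ be a subcomplex. An equivariant map $g\colon Y\to m\sigma$ with no zeros on $Y'$ has a relative Euler class in the equivariant stable cohomotopy group $\pi^{m\sigma}_{C_2}(Y,Y')$. This class is natural in the pair. It is $a^m$ when $Y'$ is empty, and it is multiplied by $a$ when $g$ is composed with the inclusion $m\sigma\subset(m+1)\sigma$.

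\begin{thm}[{\cite[Part II, Section 4]{CJ98}}]\label{thm: Euler}
If $\dim Y<2(m-1)$ and the relative Euler class of $g$ is zero, then the restriction of $g$ to $Y'$ extends to an equivariant map $Y\to m\sigma\setminus\{0\}$.
\end{thm}

\subsection{From immersions to embeddings}

For a polyhedron, an immersion means a locally injective continuous map. A regular homotopy means a homotopy $f_s$ for which the map $(x,s)\mapsto(f_s(x),s)$ is locally injective. Smooth immersions and regular homotopies have these properties.

\begin{thm}\label{thm: embedding}
Let $M$ be a closed smooth $n$-manifold or a compact $n$-polyhedron. Let $z=0$, or let $z\geq 1$ and suppose that $M$ is a closed $z$-connected manifold. Let $d$ and $j$ be integers with
\[
1\leq d\leq n,\qquad 0\leq j\leq\min\{(d+2z)/3,\ d/2\}-2\sqrt d.
\]
\begin{enumerate}
\item If $M$ immerses in $\R^{2n-d}$, then $M$ embeds in $\R^{2n-j}$.
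\item Regularly homotopic embeddings of $M$ in $\R^{2n+1-d}$ become isotopic in $\R^{2n+1-j}$.
\end{enumerate}
\end{thm}

\begin{proof}
The hypotheses give $d\geq 16$ and $2j\leq n-16$. So the dimension conditions of Theorems \ref{thm: HW} and \ref{thm: Euler} hold wherever we use them below.

Triangulate $M$, and choose a small invariant regular neighbourhood of the diagonal in $M\times M$. Let $F$ be the closure of its complement and let $\partial F$ be its frontier. Then $F$ is a finite free $C_2$-complex of dimension at most $2n$, and $F\to M\times M\setminus\Delta$ is an equivariant homotopy equivalence. By compactness, we may assume that the given immersion, or every stage of the given regular homotopy, separates the two points of each pair in $\partial F$.

Writing $\mathbb{D}$ for the Spanier--Whitehead dual, put
\[
X=\Sigma^n\mathbb{D}(M_+),\qquad Z=S^{n\rho}\otimes\mathbb{D}(F_+),\qquad Z'=S^{n\rho}\otimes\mathbb{D}(F/\partial F).
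\]
Then $X$ is finite and connective, and $NX\simeq S^{n\rho}\otimes\mathbb{D}((M\times M)_+)$. The spectra $Z$ and $Z'$ are finite and free, and $Z$ is connective. If $z\geq 1$, then Poincar\'e--Lefschetz duality gives
\[
H_i(Z;\mathbb{Z})\cong H^{2n-i}(F;\mathbb{Z})\cong H_i(M\times M,\Delta;\mathbb{Z}),
\]
which is zero for $i\leq z$. So $Z$ is $z$-connective in all cases.

The quotient map $F_+\to F/\partial F$ factors as the inclusion $F_+\to(M\times M)_+$ followed by the map that collapses the regular neighbourhood. Dually, we obtain maps
\[
Z'\longrightarrow NX\xrightarrow{\ \gamma\ }Z.
\]
Since $Z'$ is free, the first map lifts to $(NX)_h$. Theorem \ref{thm: vanishing} therefore shows that
\begin{equation}\label{eq: geometric}
a^{d-j}\text{ annihilates the image of }\pi_VZ'\to\pi_VZ
\end{equation}
whenever $V=p+q\sigma$ has dimension $d$ and $p\geq d/2$.

For (1), let $f$ be an immersion in $\R^{m_0}$, where $m_0=2n-d$. The map $(x,y)\mapsto f(x)-f(y)$ has no zeros on $\partial F$. Its relative Euler class lies in
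\[
\pi^{m_0\sigma}_{C_2}(F,\partial F)=\pi_VZ',\qquad V=n\rho-m_0\sigma,
\]
and has image $a^{m_0}$ in $\pi^{m_0\sigma}_{C_2}(F)=\pi_VZ$. Here $|V|=d$ and $p=n$. By \eqref{eq: geometric}, the class $a^{m_0+d-j}=a^{2n-j}$ is zero on $F$. Theorem \ref{thm: Euler} gives an equivariant map $F\to S((2n-j)\sigma)$, and Theorem \ref{thm: HW} gives the embedding.

For (2), let $f_s$ be a regular homotopy between embeddings in $\R^{m_0}$, where now $m_0=2n+1-d$. Put $I=[0,1]$. The map $(x,y,s)\mapsto f_s(x)-f_s(y)$ on $F\times I$ has no zeros on $\partial F\times I\cup F\times\partial I$. Its relative Euler class lies in $\pi_VZ'$ for $V=n\rho+1-m_0\sigma$. Here $|V|=d$ and $p=n+1$. The image of this class in $\pi_VZ$ is the Euler class relative to $F\times\partial I$. By \eqref{eq: geometric}, the latter becomes zero when $\R^{m_0}$ is included in $\R^{2n+1-j}$. By Theorem \ref{thm: Euler}, the equivariant maps to $S((2n+1-j)\sigma)$ defined by $f_0$ and $f_1$ are equivariantly homotopic. Theorem \ref{thm: HW} gives the isotopy.
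\end{proof}

The two remaining results of the introduction follow by applying Theorem \ref{thm: embedding} to known immersions.

\begin{cor}\label{cor: parallelisable}
Every closed stably parallelisable $n$-manifold embeds smoothly in $\R^m$ for all $m\geq\frac53n+2\sqrt n+2$.
\end{cor}

\begin{proof}
We may assume that $n\geq 2$. By \cite{Hir59}, the manifold immerses in $\R^{n+1}$. Put $d=n-1$ and $j=\lfloor d/3-2\sqrt d\rfloor$. The manifold embeds in $\R^{2n-j}$, by Theorem \ref{thm: embedding} if $j\geq 0$ and by Whitney's theorem otherwise. Finally, $2n-j<\frac53n+2\sqrt n+\frac43$.
\end{proof}

\begin{cor}\label{cor: alpha}
Every closed smooth $n$-manifold embeds smoothly in $\R^m$ for all $m\geq 2n-\alpha(n)/3+2\sqrt{\alpha(n)}+1$.
\end{cor}

\begin{proof}
For $n\geq 2$, the manifold immerses in $\R^{2n-\alpha(n)}$ by \cite{Coh85}. Now argue as in Corollary \ref{cor: parallelisable} with $d=\alpha(n)$.
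\end{proof}

\begin{rem}
For a closed $z$-connected stably parallelisable $n$-manifold with $z\leq n/4$, Theorem \ref{thm: embedding} gives an embedding in dimension $(5n-2z)/3+O(\sqrt n)$. This interpolates between Corollary \ref{cor: parallelisable} and the conjectured value $3n/2$, which it reaches up to the error term at $z=n/4$.
\end{rem}

\end{document}
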